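\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,parskip}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newcommand{\E}{\mathbb E}
\newcommand{\LP}{\mathrm{LP}}
\newcommand{\OPT}{\mathrm{OPT}}
\newcommand{\eps}{\varepsilon}

\title{Efficiency, Tractability, and Learnability in Online Subadditive Allocation:\\ A $(4+\eps)$ Prophet Inequality in Polynomial Time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent We study the online allocation of $m$ indivisible items to $n$ bidders with independent subadditive valuations. Correa and Cristi (2023) showed that a $(6+\eps)$-competitive policy exists, but their proof is non-constructive and uses the distributions in full. In polynomial time, the best ratio known to us is $O(\log\log m)$. We give a $(4+\eps)$-competitive algorithm whose running time, number of demand queries, and number of samples are polynomial in $n$, $m$, and $1/\eps$. The algorithm forecasts the contention for each item by replaying its own allocation rule on sampled markets. The rule depends on these forecasts, so the two must form a fixed point. We show that this fixed point is unique and can be evaluated locally. A second algorithm is $4.8$-competitive without knowing the arrival order. With no limit on computation, we also obtain a truthful $4$-competitive mechanism.
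\end{abstract}

\section{Introduction}

Platforms that sell computing capacity, advertising slots, or licenses often serve customers one at a time. Each customer wants a bundle of items, and whatever is handed out cannot be offered to later arrivals. The platform usually has records of past markets but no formula for future demand. A broad model of preferences in such markets is \emph{subadditivity}: the union of two bundles is worth at most the sum of their values.

The planner then has three objectives. The allocation should be \emph{efficient}, earning a constant fraction of the welfare achievable in hindsight. It should be \emph{tractable}, although a valuation has exponentially many entries. It should also be \emph{learnable} from polynomially many past markets.

For the smaller class of fractionally subadditive (XOS) valuations, item prices meet all three objectives (Feldman et al., 2015; D\"utting et al., 2024). For subadditive valuations, two incomparable results stand. D\"utting et al.\ (2020) compute item prices in polynomial time but lose a factor $O(\log\log m)$. Correa and Cristi (2023) lose only $6+\eps$, but their policy comes from a fixed-point theorem in a space of exponential dimension. This leaves the following question open.
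\begin{center}
\textbf{\textit{(Q). Can a polynomial-time online algorithm with only sample access\\ be constant-competitive for subadditive bidders?}}
\end{center}

We show that it can, and with a better constant than the existence proof provides.

Our approach resembles an idea from a different problem. In their work on constrained allocation to strategic agents, Dai, Golrezaei, and Jaillet (2025) predict the consumption that a rule will cause by running it counterfactually on historical data. Their rule is itself chosen using that prediction, and they settle the circularity with a fixed point. We face a similar circularity in the contention for individual items. They assume an oracle for their fixed point, whereas we have to compute ours.

\subsection{Overview of the Model}

Bidders $1,\dots,n$ arrive in order, with valuations drawn independently from unknown distributions. The planner can sample these distributions and can ask value and demand queries. Each bidder receives a set of unsold items on arrival. An algorithm is $c$-competitive if its expected welfare is at least $1/c$ times the expected offline optimum. All our guarantees hold against a larger benchmark, the ex-ante relaxation defined in Section~\ref{sec:setup}.

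\subsection{Overview of the Results}

We propose the \textbf{C}ounterfactual \textbf{R}eplay (\texttt{CR}) framework, which has two components.
\begin{enumerate}
\item \textbf{Covering a Request with Four Markets.} Each bidder requests a bundle. The real market and three sampled markets are exchangeable, and we arrange that every requested item is won in at least one of the four. Subadditivity then gives the bidder a quarter of the bundle's value.
\item \textbf{Making Forecasts Self-Consistent.} The cover requires a forecast of the priority needed to win each item. We obtain it by replaying the same rule on sampled markets, whose bidders need forecasts of their own. Our main technical result is that the priorities solving this recursion have exponentially decaying tails.
\end{enumerate}

Two forecasting subroutines lead to two algorithms.

\paragraph{The Baseline Algorithm (\texttt{CR.Height}).}
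A pessimistic forecast works when each item receives less than half a request in expectation. Mixed with a greedy rule, it has ratio $4+\frac{e}{2(e-1)}+\eps$, which is below $4.8$ for small $\eps$ (Corollary~\ref{cor:base}). It uses $O(nm\eps^{-4}\log(m/\eps))$ samples per distribution and need not know the arrival order.

\paragraph{The Main Algorithm (\texttt{CR.FP}).}
A forecast that tracks when the replayed sales occur removes the restriction to half a request. The ratio becomes $4+\eps$, with time, queries, and samples polynomial in $n$, $m$, and $1/\eps$ (Corollary~\ref{cor:main}). This algorithm uses the arrival order. The degree of the polynomial in our analysis is a very large absolute constant.

\paragraph{Strategic Bidders.}
The guarantee carries over to a truthful mechanism with ratio $4$ (Theorem~\ref{thm:truth}). We do not claim that this mechanism runs in polynomial time.

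\subsection{Related Literature}

\paragraph{Prophet Inequalities for Subadditive Bidders.}
No ratio below $2$ is possible even for one item (Krengel and Sucheston, 1977). Feldman et al.\ (2015) match this for XOS bidders and obtain $O(\log m)$ for subadditive ones, which D\"utting et al.\ (2020) improve to $O(\log\log m)$. The closest work to ours is Correa and Cristi (2023). Their bidders draw random scores for the items, an imaginary market sets the thresholds, and their Mirror Lemma exchanges the real and imaginary markets. We use both the imaginary market and the exchange. Our contribution is the explicit recursive construction of the scores, their dependence on arrival time, and the analysis that yields the factor $4$.

\paragraph{Offline Rounding and Contention Resolution.}
Feige (2009) rounds the configuration LP offline within a factor $2$. He places sampled bundles on the edges of a locally tree-like graph and splits each bundle between the two endpoints. Our trees of sampled markets are an online relative of that construction. Beating a random price with an independent copy of it is an idea of Feldman et al.\ (2013). In the language of Feldman et al.\ (2016), our result is an online contention resolution scheme that preserves subadditive value.

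\paragraph{Allocation from Samples.}
D\"utting et al.\ (2024) obtain a constant ratio for XOS bidders from one sample, and $2+\eps$ from polynomially many. When every resource has a large supply, one sample gives a ratio close to $1$ (Ghuge et al., 2025; Faw et al., 2026). These results do not cover subadditive bidders with unit supply.

\section{Problem Formulation}\label{sec:setup}

\paragraph{Notations.} We write $[n]=\{1,\dots,n\}$ and $a_+=\max\{a,0\}$. A maximum over the empty set is $0$. Throughout, $0<\eps\le 1/20$.

\subsection{Valuations, Samples, and Queries}

Bidder $i$ has a valuation $v_i\colon 2^{[m]}\to\mathbb R_{\ge0}$ that is monotone and satisfies $v_i(\varnothing)=0$ and $v_i(A\cup B)\le v_i(A)+v_i(B)$. The valuations $v_i\sim\mathcal V_i$ are independent, with $\E[v_i([m])]<\infty$. The arrival order is fixed in advance, and we number the bidders by it. When bidder $i$ arrives, the planner irrevocably gives them a set $A_i$ of unsold items.

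A \emph{sample profile} is an independent draw from $\prod_i\mathcal V_i$. Real and sampled valuations are accessed by value queries and demand queries. A demand query returns a maximizer of $v(S)-\sum_{j\in S}\lambda_j$ for given prices $\lambda$. As usual, running times are also polynomial in the bit length of the values.

\subsection{Request Rules and the Benchmark}

A \emph{request rule} assigns to each bidder $i$ a randomized map from $v_i$ to a set $S_i\subseteq[m]$, with independent randomness for different bidders. Its \emph{value} is $\sum_i\E[v_i(S_i)]$, and its \emph{load} is $\max_j\sum_i\Pr\{j\in S_i\}$. Let $\LP(b)$ be the supremum of the value over request rules of load at most $b$.

The function $\LP$ is nondecreasing, and it is concave because rules can be mixed. Value and load depend only on the laws of the individual pairs $(v_i,S_i)$. Hence any random sets $B_1,\dots,B_n$, however they are correlated, satisfy
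\begin{equation}\label{eq:marginal}
\max_j\sum_i\Pr\{j\in B_i\}\le b\quad\Longrightarrow\quad\sum_i\E[v_i(B_i)]\le\LP(b).
\end{equation}
In particular, the expected welfare $\OPT$ of the offline optimum is at most $\LP(1)$.

\section{Allocation Design: The Counterfactual Replay Framework}

\subsection{Challenge with Subadditive Bidders: Marginals Do Not Control Value}

An XOS bidder who keeps each requested item with probability $1/2$ keeps half of the value. This fails for subadditive bidders, as a standard example shows. Let the items be the nonzero vectors of $\mathbb F_2^d$. Let $v(A)$ be the least number of sets $\{x:\langle a,x\rangle=1\}$ needed to cover $A$. The full bundle has value $d$. A random set of this form, with $a\neq0$, contains each item with probability at least $1/2$ and has value $1$.

Subadditivity does control \emph{covers}. If four identically distributed sets always cover $S$, each has expected value at least $v(S)/4$. We therefore need four coupled runs of one algorithm that cover all items simultaneously.

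\subsection{Algorithmic Design: Requests, Replay Trees, and Priorities}

\subsubsection{Requests from Samples.}
We obtain a bidder's request by inserting the bidder into a sampled market and solving its LP. This step is standard; compare Kesselheim et al.\ (2013). The proof is in Appendix~\ref{app:request}.

\begin{lemma}[Requests]\label{lem:request}
For $b\in\{1/2,1\}$, there is a request rule with load at most $(1-\eps)b$ and value at least $(1-3\eps)\LP(b)$. One request takes $O(\eps^{-2}\log(m/\eps))$ sample profiles and polynomially many steps and queries.
\end{lemma}

\subsubsection{Replay Trees.}
Fix a request rule. A \emph{replay tree} $X$ is an infinite random tree built from the following independent parts:
\begin{itemize}
\item at the root, a request $S_k(X)$ for each bidder $k$, generated from a fresh valuation;
\item at the root, a tie-breaker $\xi^j(X)$ for each item $j$, uniform on $[0,1)$;
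\item for each bidder $k$, two subtrees $X_k^1$ and $X_k^2$, which are again replay trees.
\end{itemize}
A node is generated only when it is first visited. All items use the same tree.

\subsubsection{Thresholds and Priorities.}
A \emph{forecasting subroutine} specifies, for each item $j$, a threshold $h^j(Y)$ for every tree $Y$. It also specifies a priority $p_i^j(Z,Z')=p_i^j(Z',Z)$ for every bidder $i$ and every pair of trees. The priority of bidder $k$ within a tree $X$ is
\[
z_k^j(X):=p_k^j(X_k^1,X_k^2).
\]
The subroutine has \emph{cost} $C$ if evaluating any one threshold or priority on independent replay trees takes at most $C$ node visits in expectation.

\begin{center}
\fbox{\begin{minipage}{0.93\linewidth}
\textbf{Algorithm 1: Counterfactual Replay (\texttt{CR})}
\begin{enumerate}
\item Draw a replay tree $Y$ and compute $h^j(Y)$ for every item $j$.
\item When bidder $i$ arrives, compute the request $S_i$ from $v_i$ and draw two fresh replay trees $X_i^1,X_i^2$. Give the bidder every unsold $j\in S_i$ with $p_i^j(X_i^1,X_i^2)\ge h^j(Y)$.
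\item If the number of node visits ever exceeds $3mC/\eps$, stop and allocate nothing further.
\end{enumerate}
\end{minipage}}
\end{center}

The real requests and the trees $X_i^1,X_i^2$ form a replay tree $X$, once we add unused tie-breakers at its root. The real market is thus a copy of the markets being replayed.

\subsection{\texttt{CR} Guarantee: Self-Consistency Implies Efficiency}

For an item $j$, we say that $X$ is \emph{open at $i$ against $Y$} if
\[
z_k^j(X)<h^j(Y)\qquad\text{for all }k<i\text{ with }j\in S_k(X).
\]
This means that $j$ is still unsold at step $i$ when market $X$ is run with the thresholds of $Y$.

\begin{definition}[Self-Consistency]
A pair $(X,Y)$ is \emph{consistent at $(i,j)$} if at least one of the following holds:
\begin{itemize}
\item $X$ is open at $i$ against $Y$, and $h^j(Y)\le p_i^j(X,Y)$;
\item $Y$ is open at $i$ against $X$, and $h^j(X)\le p_i^j(X,Y)$.
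\end{itemize}
A subroutine is \emph{$\delta$-self-consistent} if, for each $i$, two independent replay trees are consistent at $(i,j)$ for all $j$ with probability at least $1-\delta$.
\end{definition}

In words, the forecast $p_i^j(X,Y)$ is high enough to win item $j$ in one of the two replays.

\begin{theorem}[\texttt{CR} Framework]\label{thm:cr}
Suppose that the request rule has load at most $1$ and that the subroutine is $\delta$-self-consistent with cost $C$. Then Algorithm 1 ensures, for every bidder $i$,
\[
\E[v_i(A_i)\mid v_i,S_i]\ge\Big(\frac{1-2\delta}{4}-\eps\Big)v_i(S_i).
\]
\end{theorem}

\subsection{Proof Sketch of Theorem~\ref{thm:cr}}

Bidder $i$'s outcome depends on two pairs of trees: the real and threshold markets $(X,Y)$, and the bidder's own pair $(Z,Z')$. For each item, one pair has a forecast at least as large as the other's. Used as a priority, that forecast wins the item in one of the two replays of the other pair. The four resulting runs have the same law and cover the request. Appendix~\ref{app:cr} gives the full proof.

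\section{Forecasting Subroutines: Replay and Fixed Points}

We now fix an item $j$ and drop it from the notation. Let $Q(X)=\{k:j\in S_k(X)\}$ be the set of bidders who request it, and let $x_k=\Pr\{k\in Q(X)\}$.

\subsection{Baseline: Heights and the Half-Load Barrier}

The subroutine \texttt{Height} sets
\begin{equation}\label{eq:height}
h(X)=\max_{k\in Q(X)}\big(1+z_k(X)\big),\qquad p_i(X,Y)=\max\{h(X),h(Y)\}.
\end{equation}
Thus $h(X)$ is the height of the tree obtained by keeping only the subtrees of requesting bidders.

\begin{theorem}[\texttt{Height} Subroutine]\label{thm:height}
At load at most $(1-\eps)/2$, \texttt{Height} is $0$-self-consistent and has cost $2/\eps$.
\end{theorem}
\begin{proof}
The retained tree is a Galton--Watson tree with mean offspring $2\sum_kx_k\le1-\eps$. It is almost surely finite, and its expected size is at most $1/\eps$. Suppose that $h(X)\le h(Y)$. Every $k\in Q(X)$ has $z_k(X)<h(X)\le h(Y)$, so $X$ is open at every $i$ against $Y$. Moreover, $h(Y)=p_i(X,Y)$.
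\end{proof}

Halving the load can halve the value. When the loss is large, however, plain greedy allocation does well. Let $\theta=\frac{e}{2(e-1)}<0.791$. With probability $4/(4+\theta)$, the algorithm \texttt{CR.Height} runs Algorithm 1 with \texttt{Height} and the rule of Lemma~\ref{lem:request} for $b=1/2$. Otherwise it uses the rule for $b=1$ and gives each bidder all requested items that are unsold.

\begin{corollary}[\texttt{CR.Height} Algorithm]\label{cor:base}
Without knowing the arrival order, \texttt{CR.Height} ensures:
\begin{enumerate}
\item \textbf{Efficiency.} Its expected welfare is at least $(1-10\eps)\LP(1)/(4+\theta)$.
\item \textbf{Tractability.} It uses $\mathrm{poly}(n,m,1/\eps)$ steps and queries.
\item \textbf{Learnability.} It uses $O(nm\eps^{-4}\log(m/\eps))$ sample profiles.
\end{enumerate}
\end{corollary}

The proof is in Appendix~\ref{app:main}. The restriction on the load is inherent in \eqref{eq:height}. Above load $1/2$ the branching process is supercritical, and heights are infinite with positive probability.

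\subsection{Breaking the Barrier: Forecasting the Time of Sale}

\texttt{Height} always reports the larger of the two thresholds. Yet the replay with the smaller threshold may not have sold the item by step $i$, and then the smaller threshold is a valid forecast. The subroutine \texttt{FP} runs both replays up to step $i$ and reports the lowest threshold at which the item is still available. With the cap $R=1+\lceil1501\ln(2m/\eps^2)\rceil$, it is defined by
\begin{equation}\label{eq:fp}
\begin{aligned}
h(X)&=\min\Big\{R,\ \xi(X)+\max_{k\in Q(X)}\big(1+\lfloor z_k(X)\rfloor\big)\Big\},\\
o_i(X,Y)&=\begin{cases}h(Y)&\text{if $X$ is open at $i$ against $Y$,}\\ R&\text{otherwise,}\end{cases}\\
p_i(X,Y)&=\min\{o_i(X,Y),\,o_i(Y,X)\},\qquad z_k(X)=p_k(X_k^1,X_k^2).
\end{aligned}
\end{equation}
Only the relative order of the tie-breakers affects the allocation, so no infinite precision is needed.

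\begin{theorem}[\texttt{FP} Subroutine]\label{thm:fp}
System \eqref{eq:fp} has a unique solution with values in $[0,R]$. At load at most $1-\eps$, this solution is $\eps$-self-consistent and has cost $16^R$.
\end{theorem}

Let \texttt{CR.FP} be Algorithm 1 with \texttt{FP} and the rule of Lemma~\ref{lem:request} for $b=1$.

\begin{corollary}[\texttt{CR.FP} Algorithm]\label{cor:main}
Given the arrival order, \texttt{CR.FP} ensures:
\begin{enumerate}
\item \textbf{Efficiency.} Its expected welfare is at least $(1-9\eps)\LP(1)/4\ge(1-9\eps)\OPT/4$.
\item \textbf{Tractability.} It uses $\mathrm{poly}(n,m,1/\eps)$ steps and queries.
\item \textbf{Learnability.} It uses $n\cdot\mathrm{poly}(m,1/\eps)$ sample profiles.
\end{enumerate}
\end{corollary}

Rescaling $\eps$ gives the ratio $4+\eps$. No bound on the range of the values is needed.

\subsection{Tackling Circularity and Growth}

\subsubsection{Circularity.}
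A priority depends on the sales in a replay. Those sales depend on the priorities of the replayed bidders, and so on down an infinite tree. The dependence is discontinuous. It is also not monotone, since raising a threshold can reopen a market and lower a forecast. However, knowing $p_i$ up to level $r$ requires only the priorities up to level $r-1$, together with those of \emph{earlier} bidders up to level $r$. The recursion is therefore well-founded in the pair $(r,i)$.

\subsubsection{Growth.}
The tree of requests may now be supercritical, so its size no longer bounds the priorities. We must show that they seldom reach the cap $R$. A high priority is passed up the tree in only three situations: it occurs early, it occurs in both markets, or its market has already sold the item.

\subsection{Proof Sketch of Theorem~\ref{thm:fp}}

\paragraph{Step 1: Bounding early sales.}
Measure time by $t_i=\sum_{k<i}x_k$. The fixed point makes a request's priority an independent copy of the forecast it has to beat, so a request wins with probability at most $1/2$. The item is therefore sold before step $i$ with probability at most $t_i/2$. Lemma~\ref{lem:early} proves a conditional form of this bound.

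\paragraph{Step 2: Comparing with a convex curve.}
Suppose that high priorities are rare but persist from one level to the next. Let $W(t)$ be the fraction of them that occurs before time $t$. To first order, Step 1 gives $W'\le2W+t(1-W)$ with $W(0)=0$. The curve $t^2$ is a supersolution with slack $t(1-t)^2$. This would force $W(1)<1$, although $W(1)=1$ by definition.

\paragraph{Step 3: Obtaining a rate.}
Lemmas~\ref{lem:barrier} and~\ref{lem:decay} make this comparison exact for arbitrary $x_k$ and turn the slack into geometric decay. Hence $R=O(\log(m/\eps))$ levels suffice. The full proof is in Appendix~\ref{app:fp}.

\section{Extension: Strategic Bidders}

Suppose that valuations are private and that each bidder maximizes value minus payment. Banihashem et al.\ (2024) showed that prophet inequalities can be implemented with dynamic bundle prices. We include the short dynamic-programming argument for our setting.

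\begin{theorem}[Truthful Mechanism]\label{thm:truth}
For known distributions and arrival order, there is a dominant-strategy truthful, individually rational online mechanism with expected welfare at least $\LP(1)/4$.
\end{theorem}
\begin{proof}
Let $G_{n+1}\equiv0$ and $G_i(U)=\E\big[\max_{A\subseteq U}\{v_i(A)+G_{i+1}(U\setminus A)\}\big]$. By backward induction, each $G_i$ is monotone and no online algorithm has expected welfare above $G_1([m])$. Letting $\eps\to0$ in Corollary~\ref{cor:main} gives $G_1([m])\ge\LP(1)/4$.

When the unsold set is $U$, offer bidder $i$ each $A\subseteq U$ at price $G_{i+1}(U)-G_{i+1}(U\setminus A)$. This menu does not depend on $v_i$, and the empty set is free. Every utility-maximizing choice attains the maximum in the definition of $G_i(U)$. The expected welfare is therefore $G_1([m])$.
\end{proof}

\section{Conclusion and Future Directions}

Constant-competitive online allocation to subadditive bidders is possible in polynomial time and from samples. Replaying the allocation rule on sampled markets produces a fixed point that can be evaluated locally, and it lowers the ratio from $6+\eps$ to $4+\eps$.

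We do not determine the optimal ratio, which lies between $2$ and $4$. We also leave open whether a single sample suffices for a constant ratio, and whether a constant ratio can be attained truthfully in polynomial time. Finally, our bound $16^R$ is a polynomial in $m/\eps$ whose degree is in the thousands. A sharper analysis would be needed to make \texttt{CR.FP} as economical as the baseline.

\section*{References}
{\small
K. Banihashem, M. Hajiaghayi, D. Kowalski, P. Krysta, and J. Olkowski. Power of posted-price mechanisms for prophet inequalities. SODA, 2024.

L. Blumrosen and N. Nisan. On the computational power of demand queries. \emph{SIAM Journal on Computing}, 2009.

J. Correa and A. Cristi. A constant factor prophet inequality for online combinatorial auctions. STOC, 2023.

Y. Dai, N. Golrezaei, and P. Jaillet. Efficiency, feasibility, and incentive-awareness in constrained online resource allocation. arXiv:2507.09473, 2025.

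P. D\"utting, T. Kesselheim, and B. Lucier. An $O(\log\log m)$ prophet inequality for subadditive combinatorial auctions. FOCS, 2020.

P. D\"utting, T. Kesselheim, B. Lucier, R. Reiffenh\"auser, and S. Singla. Online combinatorial allocations and auctions with few samples. FOCS, 2024.

M. Faw, S. Singla, and Y. Wang. Online allocation using few samples. arXiv:2609.17343, 2026.

U. Feige. On maximizing welfare when utility functions are subadditive. \emph{SIAM Journal on Computing}, 2009.

M. Feldman, H. Fu, N. Gravin, and B. Lucier. Simultaneous auctions are (almost) efficient. STOC, 2013.

M. Feldman, N. Gravin, and B. Lucier. Combinatorial auctions via posted prices. SODA, 2015.

M. Feldman, O. Svensson, and R. Zenklusen. Online contention resolution schemes. SODA, 2016.

R. Ghuge, S. Singla, and Y. Wang. Single-sample and robust online resource allocation. STOC, 2025.

T. Kesselheim, K. Radke, A. T\"onnis, and B. V\"ocking. An optimal online algorithm for weighted bipartite matching and extensions to combinatorial auctions. ESA, 2013.

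U. Krengel and L. Sucheston. Semiamarts and finite values. \emph{Bulletin of the AMS}, 1977.
}

\appendix
\begin{center}\LARGE Technical Appendices\end{center}

\section{Proof of Main Theorems}\label{app:main}

\begin{proof}[Proof of Corollary~\ref{cor:base}]
Let $w_1$ and $w_2$ be the expected welfare of the replay branch and of the greedy branch. Lemma~\ref{lem:request} and Theorems~\ref{thm:cr} and~\ref{thm:height} give
\[
4w_1\ge(1-4\eps)(1-3\eps)\LP(1/2)\ge\LP(1/2)-7\eps\LP(1).
\]
In the greedy branch, bidder $i$ loses the set $B_i=S_i\cap\bigcup_{k<i}S_k$. Fix an item $j$. Let $N$ be its number of requests, and let $x=\E[N]=\sum_kx_k\le1$. Then
\[
\sum_i\Pr\{j\in B_i\}=\E[(N-1)_+]=x-1+\prod_k(1-x_k)\le x-1+e^{-x}\le1/e.
\]
By subadditivity and \eqref{eq:marginal}, $w_2\ge(1-3\eps)\LP(1)-\LP(1/e)$. Since $\theta/e+(1-\theta)=1/2$, concavity gives $\LP(1/2)\ge\theta\LP(1/e)+(1-\theta)\LP(1)$. Combining these bounds,
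\[
4w_1+\theta w_2\ge(1-10\eps)\LP(1).
\]
Dividing by $4+\theta$ proves the welfare bound. The algorithm generates $O(m/\eps^2)$ nodes with $n$ requests each, so Lemma~\ref{lem:request} gives the other two claims. Neither branch uses the order of future arrivals.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:main}]
By Lemma~\ref{lem:request} and Theorems~\ref{thm:cr} and~\ref{thm:fp}, the expected welfare is at least $\frac14(1-6\eps)(1-3\eps)\LP(1)\ge\frac14(1-9\eps)\LP(1)$. There are $O(m16^R/\eps)=\mathrm{poly}(m,1/\eps)$ node visits, and each needs at most $n$ new requests.
\end{proof}

\section{Requests and the Replay Framework}

\subsection{Proof of Lemma~\ref{lem:request}}\label{app:request}

Let $K=\lceil20\eps^{-2}\ln(m/\eps)\rceil$. For $K$ profiles $(v_{a,k})_{a\in[K],k\in[n]}$, consider the configuration LP
\[
\max_{y\ge0}\ \sum_{a,k,S}y_{a,k,S}\,v_{a,k}(S)\qquad\text{s.t.}\qquad
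\sum_Sy_{a,k,S}=1\ \ \forall a,k;\qquad\sum_{a,k}\sum_{S\ni j}y_{a,k,S}\le bK\ \ \forall j.
\]
Demand queries give a separation oracle for its dual. The ellipsoid method therefore finds an optimal solution of polynomial support with polynomially many steps and queries (Blumrosen and Nisan, 2009). Fix one such deterministic solver.

Given $v_i$, draw $K$ fresh profiles and a uniform $a\in[K]$, and replace $v_{a,i}$ by $v_i$. Solve the LP and draw a set $S_i^\circ$ from the distribution $y_{a,i,\cdot}$. Output $S_i=S_i^\circ$ with probability $1-\eps$, and $S_i=\varnothing$ otherwise.

\paragraph{Load.}
For every $i$ and $a$, the solver's input has the law of $K$ independent profiles. Hence
\[
\sum_i\Pr\{j\in S_i^\circ\}=\frac1K\,\E\Big[\sum_{a,k}\sum_{S\ni j}y_{a,k,S}\Big]\le b.
\]

\paragraph{Value.}
For the same reason, $\sum_i\E[v_i(S_i^\circ)]$ is $1/K$ times the expected optimum of the LP. To bound that optimum, take any request rule with load at most $b$ and value $V$. Let each of the $nK$ bidders independently follow it with probability $1-\eps$ and request nothing otherwise. Use these requests as the LP solution if they respect all capacities, and use the empty allocation if they do not.

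Condition on one bidder's valuation and request. The number of other requests for a given item is a sum of independent Bernoulli variables with mean at most $(1-\eps)bK$. Since $bK-1\ge(1-\eps/2)bK$, Bernstein's inequality shows that this number exceeds $bK-1$ with probability at most $e^{-\eps^2K/20}\le\eps/m$. All capacities therefore hold with conditional probability at least $1-\eps$, and the expected optimum is at least $(1-\eps)^2KV$. Taking the supremum over $V$, our rule has value at least $(1-\eps)^3\LP(b)\ge(1-3\eps)\LP(b)$. \qed

\subsection{Proof of Theorem~\ref{thm:cr}}\label{app:cr}

Fix $i$ and condition on $(v_i,S_i)$. At first, ignore the stopping rule in line 3 of Algorithm 1.

\paragraph{Step 1: Four independent trees.}
For any four trees, define
\[
\Gamma(X,Y;Z,Z')=\big\{j:\ X\text{ is open at $i$ against $Y$ for item $j$, and }p_i^j(Z,Z')\ge h^j(Y)\big\}.
\]
Let $Y$ be the threshold tree, and let $(Z,Z')$ be the two trees drawn for bidder $i$. Form $X$ from the real market by replacing bidder $i$'s request and two subtrees with independent copies. Then $X,Y,Z,Z'$ are independent replay trees, and they are independent of $(v_i,S_i)$. Whether $X$ is open at $i$ against $Y$ depends on $X$ only through the bidders before $i$. Consequently,
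\[
A_i=S_i\cap\Gamma(X,Y;Z,Z').
\]

\paragraph{Step 2: The cover.}
The four sets
\[
\Gamma(X,Y;Z,Z'),\qquad\Gamma(Y,X;Z,Z'),\qquad\Gamma(Z,Z';X,Y),\qquad\Gamma(Z',Z;X,Y)
\]
have the same law. With probability at least $1-2\delta$, both $(X,Y)$ and $(Z,Z')$ are consistent at $(i,j)$ for all $j$. On this event, consider any item $j$. If $p_i^j(X,Y)\le p_i^j(Z,Z')$, consistency of $(X,Y)$ puts $j$ in one of the first two sets. Otherwise, consistency of $(Z,Z')$ puts it in one of the last two. The four sets thus cover $[m]$, and subadditivity gives
\[
4\,\E[v_i(A_i)\mid v_i,S_i]\ge(1-2\delta)\,v_i(S_i).
\]

\paragraph{Step 3: The stopping rule.}
We count node visits up to the end of step $i$. The thresholds need at most $mC$ visits in expectation. The earlier bidders request at most $m$ items in expectation, and their subtrees are independent of their requests, so they need at most $mC$. Bidder $i$ needs at most $mC$. By Markov's inequality, the algorithm has stopped by the end of step $i$ with conditional probability at most $\eps$. By monotonicity of $v_i$, this costs at most $\eps v_i(S_i)$. \qed

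\section{The Fixed Point: Proof of Theorem~\ref{thm:fp}}\label{app:fp}

\subsection{Existence, Uniqueness, and Cost}

\begin{lemma}[Local Evaluation]\label{lem:local}
System \eqref{eq:fp} has a unique solution in $[0,R]$ on every tree. If $\sum_kx_k\le1$, its cost is at most $16^R$.
\end{lemma}
\begin{proof}
A \emph{labeling} assigns numbers $z_1,\dots,z_n\in[0,R]$ to every node. Given a labeling, the right-hand sides of \eqref{eq:fp} produce a new one. Call this map $\Phi$. We make two observations for each integer $1\le r\le R$.
\begin{itemize}
\item The value $\min\{h(X),r\}$ is determined by $\xi(X)$ and the values $\min\{z_k(X),r-1\}$ for $k\in Q(X)$. Indeed, it equals $r$ if some such $z_k(X)$ is at least $r-1$, and otherwise these priorities are known exactly.
\item The value $\min\{o_i(X,Y),r\}$ equals $r$ if $h(Y)\ge r$. Otherwise it is determined by $h(Y)$ and the values $\min\{z_k(X),r\}$ for $k\in Q(X)$ with $k<i$.
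\end{itemize}
Induction on $(r,i)$ in lexicographic order now shows the following. After at least $(r-1)n+i$ applications of $\Phi$, the value $\min\{z_i,r\}$ at any node does not depend on the initial labeling. Hence $\Phi^{Rn}$ is a constant map, and its value is the unique fixed point of $\Phi$. The labels at a node are measurable functions of the subtree rooted there.

The two observations also give a recursive procedure for $\min\{p_i(X,Y),r\}$. Let $N_r(i)$ be its expected number of node visits, and let $M_r=\max_iN_r(i)$, with $M_0=0$. Subtrees are independent of the requests at their parent, so
\[
N_r(i)\le2+2M_{r-1}+2\sum_{k<i}x_kN_r(k).
\]
Induction on $i$ gives $N_r(i)\le(2+2M_{r-1})\prod_{k<i}(1+2x_k)\le15(1+M_{r-1})$. Thus $1+M_R\le16^R$. A priority costs at most $M_R$, and a threshold at most $1+M_R$.
\end{proof}

\subsection{Decay of High Priorities}

Assume that $\sum_kx_k\le1-\eps$, and let $X,Y$ be independent replay trees. By Lemma~\ref{lem:local}, the $2n$ variables $\mathbf 1[k\in Q(X)]$ and $z_k(X)$ are independent, and $z_k(X)$ has the law of $p_k(X,Y)$. Because of the tie-breaker, $h(X)$ has no atom below $R$. For integers $0\le\ell\le R$, define
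\[
D_\ell=\sum_kx_k\Pr\{p_k(X,Y)\ge\ell\}.
\]

Fix an integer $0\le\ell<R$. A request $k\in Q(X)$ is \emph{high} if $z_k(X)\ge\ell$. A tree is \emph{calm} if its root has no high request, or equivalently if its threshold is below $\ell+1$. Write
\[
u_k=\Pr\{p_k(X,Y)\ge\ell\},\qquad u_k'=\Pr\{p_k(X,Y)\ge\ell+1\},\qquad t_i=\sum_{k<i}x_k,
\]
\[
P_i=\prod_{k<i}(1-x_ku_k),\qquad F=P_{n+1},\qquad q=1-F.
\]
Here $P_i$ is the probability of no high request before $i$, and $F\ge1-D_\ell>0$ is the probability of being calm.

\begin{lemma}[Early Sales]\label{lem:early}
Let $\pi_i$ be the probability that $Y$ is calm, $X$ has no high request before $i$, and $X$ is not open at $i$ against $Y$. Then $\pi_i\le FP_it_i/2$.
\end{lemma}
\begin{proof}
If $\ell=0$, every request is high and $\pi_i=0$. So let $\ell\ge1$.

\textbf{Step 1: The law of a forecast.}
Fix $k$. Let $\gamma=1-F/P_k$ be the probability of a high request at an index at least $k$. For $0\le a<\ell$, define
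\begin{align*}
\alpha_k(a)&=\Pr\{X\text{ is open at $k$ against $Y$, and }h(Y)\le a\},\\
\beta_k(a)&=\Pr\{X\text{ and $Y$ are calm, and }p_k(X,Y)\le a\}.
\end{align*}
Both functions are continuous and nondecreasing, and both vanish at $0$. Let $\bar\alpha_k$ and $\bar\beta_k$ be their limits as $a\uparrow\ell$. The event defining $\alpha_k(a)$ implies that $Y$ is calm and that $X$ has no high request before $k$. It is also independent of the requests and priorities of $X$ at indices at least $k$. Therefore
\begin{equation}\label{eq:ab}
\bar\alpha_k\le FP_k,\qquad\bar\beta_k\le F^2,\qquad(1-\gamma)\alpha_k(a)\le\beta_k(a).
\end{equation}
If $X$ is not calm, then $h(X)>a$. In that case $p_k(X,Y)\le a$ holds exactly when the event defining $\alpha_k(a)$ does. This case has probability $\gamma\alpha_k(a)$ and forces $Y$ to be calm. Adding its mirror image gives
\[
\Pr\{p_k(X,Y)\le a\}=\beta_k(a)+2\gamma\alpha_k(a).
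\]

\textbf{Step 2: The chance that a request wins.}
Let $z$ have the law of $p_k(X,Y)$. By continuity and \eqref{eq:ab},
\begin{align*}
\E\big[\alpha_k(z)\mathbf 1[z<\ell]\big]
&=\int_0^\ell\alpha_k\,d\beta_k+2\gamma\int_0^\ell\alpha_k\,d\alpha_k
\le\frac{\bar\beta_k^2}{2(1-\gamma)}+\gamma\bar\alpha_k^2\\
&\le\frac{FP_k}{2}\big(\bar\beta_k+2\gamma\bar\alpha_k\big)=\frac{FP_k}{2}(1-u_k).
\end{align*}

\textbf{Step 3: Summing over the buyer.}
On the event defining $\pi_i$, there is a first $k\in Q(X)$ with $z_k(X)\ge h(Y)$. It satisfies $k<i$ and $z_k(X)<\ell$, and there is no high request strictly between $k$ and $i$. By independence,
\[
\pi_i\le\sum_{k<i}x_k\cdot\frac{FP_k}{2}(1-u_k)\cdot\frac{P_i}{P_{k+1}}
=\frac{FP_i}{2}\sum_{k<i}x_k\,\frac{1-u_k}{1-x_ku_k}\le\frac{FP_it_i}{2}.\qedhere
\]
\end{proof}

\begin{lemma}[One Level Up]\label{lem:step}
For every $i$, we have $1-u_i'\ge F^2+F(2-t_i)(P_i-F)$.
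\end{lemma}
\begin{proof}
We give three disjoint events on which $p_i(X,Y)<\ell+1$.

The first is that both trees are calm, which has probability $F^2$. Say that $h(X)\le h(Y)$. Since $h(X)<R$, every request in $X$ has priority below $h(X)$. So $X$ is open at $i$ against $Y$, and $p_i(X,Y)\le h(Y)<\ell+1$.

The second is that $Y$ is calm, $X$ is open at $i$ against $Y$, and $X$ has a high request but none before $i$. Again $p_i(X,Y)\le h(Y)<\ell+1$. By independence and Lemma~\ref{lem:early}, this event has probability
\[
(FP_i-\pi_i)(1-F/P_i)\ge F(1-t_i/2)(P_i-F).
\]
The third event is the second with $X$ and $Y$ exchanged.
\end{proof}

\begin{lemma}[A Convex Barrier]\label{lem:barrier}
Let $0\le q<1$ and $F=1-q$. For $t\in[0,1]$ and $W\ge0$, define
\[
s(W,t)=(1-qW)\big(q+Ft+F(2-t)W\big),\qquad
\varphi(t)=qt+Ft^2-\frac F8\int_0^t\tau(1-\tau)^2\,d\tau.
\]
Then $\varphi$ is nondecreasing and convex, with $\varphi(0)=0$ and $\varphi(1)=1-F/96$. Moreover,
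\[
s(W,t)\le\varphi'(t)+2\big(W-\varphi(t)\big)_+.
\]
\end{lemma}
\begin{proof}
The properties of $\varphi$ follow by direct calculation. Put $y=q+Ft\in[q,1]$ and $B=F(2-t)-qy$. Then
\[
s(W,t)=y+BW-qF(2-t)W^2,\qquad\varphi'(t)=y+Ft-\tfrac18Ft(1-t)^2\ge y.
\]
Since $\partial s/\partial W\le B\le2$ for $W\ge0$, it suffices to treat $0\le W\le\varphi(t)$. If $B\le0$, then $s\le y$ and we are done. If $B>0$, then $W\le\varphi(t)\le ty$ gives $s\le y+tyB$. It remains to prove that
\[
F-yB-\tfrac18F(1-t)^2\ge0.
\]
Using $F(1-t)=1-y$, the left-hand side equals
\[
(1-y)^2+q(y^2+y-1)-\frac{(1-y)^2}{8(1-q)}.
\]
For $y=1$ this is $q\ge0$. For fixed $y<1$ it is concave in $q\in[0,y]$, so we check the endpoints. At $q=0$ it is $\frac78(1-y)^2$. At $q=y$ it is
\[
y^3+2y^2-\tfrac{23}8y+\tfrac78=\big(y-\tfrac12\big)^2(y+1)+\big(2y^2-\tfrac{17}8y+\tfrac58\big).
\]
The last quadratic has discriminant $\frac{289}{64}-5<0$, so the sum is positive.
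\end{proof}

\begin{lemma}[Geometric Decay]\label{lem:decay}
Let $\kappa=1/1500$. Then $D_\ell\le\eps^{-1}(1+\kappa)^{-\ell}$ for all $0\le\ell\le R$.
\end{lemma}
\begin{proof}
The sequence $D_\ell$ is nonincreasing, so we need only consider $\ell<R$ with $D_\ell>0$. Then $q>0$. Let $W_i=(1-P_i)/q$, so that $W_1=0$, $W_{n+1}=1$, and $P_i-F=q(1-W_i)$. Lemma~\ref{lem:step} becomes
\[
u_i'\le q\big(q+Ft_i+F(2-t_i)W_i\big).
\]
Let $\eta_i=x_i(u_i-u_i')/q\ge0$. Since $P_i=1-qW_i\le1$,
\[
W_{i+1}-W_i=\frac{P_ix_iu_i}{q}\le x_i\,s(W_i,t_i)+\eta_i.
\]
Convexity gives $\varphi(t_{i+1})-\varphi(t_i)\ge x_i\varphi'(t_i)$. By Lemma~\ref{lem:barrier}, the excess $\Delta_i=(W_i-\varphi(t_i))_+$ therefore satisfies
\[
\Delta_1=0,\qquad\Delta_{i+1}\le(1+2x_i)\Delta_i+\eta_i.
\]
Unrolling this recursion and using $\varphi(t_{n+1})\le\varphi(1)$, we obtain
\[
\frac F{96}\le\Delta_{n+1}\le e^2\sum_i\eta_i=\frac{e^2(D_\ell-D_{\ell+1})}{q}.
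\]
We have $F\ge1-D_\ell$, $q\ge1-e^{-D_\ell}\ge D_\ell/2$, and $192e^2<1500$. Hence $D_{\ell+1}\le D_\ell-\kappa D_\ell(1-D_\ell)$, and so
\[
\frac{D_{\ell+1}}{1-D_{\ell+1}}\le\frac{D_\ell}{1-D_\ell}\Big(1-\frac{\kappa}{1+\kappa D_\ell}\Big)\le\frac1{1+\kappa}\cdot\frac{D_\ell}{1-D_\ell}.
\]
The claim follows from $D_0\le1-\eps$.
\end{proof}

\subsection{Completing the Proof}

Lemma~\ref{lem:local} gives existence, uniqueness, and the cost. By \eqref{eq:fp}, a pair is consistent at $(i,j)$ whenever $p_i^j(X,Y)<R$. Apply Lemma~\ref{lem:step} with $\ell=R-1$, and then Lemma~\ref{lem:decay}. Since $\ln(1+\kappa)\ge1/1501$, every bidder $i$ and item $j$ satisfy
\[
\Pr\{p_i^j(X,Y)=R\}\le1-F^2\le2D_{R-1}\le\frac2\eps\,e^{-(R-1)/1501}\le\frac\eps m.
\]
A union bound over the $m$ items shows that \texttt{FP} is $\eps$-self-consistent. \qed

\end{document}
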